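\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\title{The linear law for the singular set\\ of minimizing harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider a minimizing harmonic map from a smooth domain of $\mR^n$ with connected boundary into a closed manifold with finite fundamental group. We prove that the $(n-3)$-dimensional measure of its singular set is at most a constant times the Dirichlet energy of its boundary values. This extends the linear law of Almgren and Lieb to all $n\ge3$ and answers a question of Mazowiecka, Mi\'skiewicz, and Schikorra. It follows from a stronger bound, new also for $n=3$, by the nonlocal functional of Nguyen's refined estimate for the degree. We also show that the assumption on the fundamental group cannot be removed.
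\end{abstract}

\medskip
{\tt AMS classification:} 58E20, 35B65, 46E35.

{\tt Keywords:} harmonic maps, singular set, nonlocal functionals, fractional Sobolev spaces.

\section{Introduction}

Let $n\ge3$, let $\Omega\subset\mR^n$ be a bounded smooth domain with connected boundary, and let $\cN$ be a smooth closed connected submanifold of a Euclidean space. A map $u\in H^1(\Omega,\cN)$ is a \emph{minimizing harmonic map} if it minimizes $\int_\Omega|\nabla u|^2$ among all $\cN$-valued maps with the same trace $\vp$. It is then smooth outside a relatively closed set $\sing u\subset\Omega$ of dimension at most $n-3$ \cite{SU1}. The following ``linear law'' is due to Almgren and Lieb \cite{AL} for $n=3$, $\cN=\mS^2$, $s=1$, and to Mazowiecka, Mi\'skiewicz, and Schikorra \cite{MMS} in general.

\begin{theorem}\label{thm-known}
Assume that $\pi_1(\cN)$ is finite, $1/2<s\le1$, and $sp=n-1$. There is a constant $C=C(\Omega,\cN,s)$ such that every minimizing harmonic map $u$ with trace $\vp$ satisfies
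\begin{equation}\label{law}
\cH^{n-3}(\sing u)\le C\,[\vp]_{W^{s,p}}^p .
\end{equation}
\end{theorem}

Here $\cH^k$ is the $k$-dimensional Hausdorff measure, and
$$
[\vp]^p_{W^{1,p}}=\int_{\partial\Omega}|\nabla\vp|^p,\qquad
[\vp]^p_{W^{s,p}}=\int_{\partial\Omega}\int_{\partial\Omega}\frac{|\vp(x)-\vp(y)|^p}{|x-y|^{n-1+sp}}\,dx\,dy\quad\text{for }0<s<1.
$$

The two sides of \eqref{law} scale in the same way only when $sp=2$. The authors of \cite{MMS} asked whether $sp=2$ is enough in every dimension (see their introduction and their final section). For $s=1$, the question is whether
\begin{equation}\label{question}
\cH^{n-3}(\sing u)\le C\int_{\partial\Omega}|\nabla\vp|^2 .
\end{equation}
To our knowledge, Theorem~\ref{thm-known} is the best available result. It leaves out the range $s\le1/2$ even for $n=3$.

When $n=3$ and $\cN=\mS^2$, each singular point has degree $\pm1$ \cite{BCL}, so for smooth $\vp$ there are at least $|\deg\vp|$ of them. For the degree, much more than \eqref{law} is known. Improving on \cite{BBN}, Nguyen \cite{Ng17} proved that, for $m\ge2$, $g\in C(\mS^m,\mS^m)$, and $0<\delta<1$,
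\begin{equation}\label{degree}
|\deg g|\le C(m)\mathop{\int_{\mS^m}\int_{\mS^m}}_{|g(x)-g(y)|>\delta}\frac{\delta^m}{|x-y|^{2m}}\,dx\,dy .
\end{equation}
The case $m=1$ was recently settled by Dou and Jin \cite{DJ}.

\medskip
We show that the singular set itself obeys an estimate of the type \eqref{degree}, in every dimension. For $q>1$ and $\delta>0$, set
$$
I_{\delta,q}(\vp)=\mathop{\int_{\partial\Omega}\int_{\partial\Omega}}_{|\vp(x)-\vp(y)|>\delta}\frac{\delta^q}{|x-y|^{n-1+q}}\,dx\,dy .
$$
Our main result is the following.

\begin{theorem}\label{thm-main}
Assume that $\pi_1(\cN)$ is finite and let $q>1$. There are positive constants $C$ and $\delta_0$, depending only on $\Omega$, $\cN$, and $q$, such that every minimizing harmonic map $u$ with trace $\vp$ satisfies
\begin{equation}\label{main}
\int_{\sing u}\dist(x,\partial\Omega)^{2-q}\,d\cH^{n-3}(x)\le C\,I_{\delta,q}(\vp)\quad\text{for }0<\delta<\delta_0 .
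\end{equation}
In particular, $\cH^{n-3}(\sing u)\le C\,I_{\delta,2}(\vp)$.
\end{theorem}

If $s<1$ and $q=sp$, then clearly $I_{\delta,q}(\vp)\le\delta^{q-p}[\vp]^p_{W^{s,p}}$. One also has $I_{\delta,q}(\vp)\le C[\vp]^q_{W^{1,q}}$. As in \cite{Ng06}, this follows from the maximal theorem and the inequality $|\vp(x)-\vp(y)|\le C|x-y|(g(x)+g(y))$, where $g$ is the maximal function of $|\nabla\vp|$. Since the weight in \eqref{main} is bounded below for $q\ge2$, we obtain a positive answer to the question of \cite{MMS}.

\begin{corollary}\label{cor}
If $\pi_1(\cN)$ is finite, then \eqref{law} holds, with $C=C(\Omega,\cN,s,p)$, whenever $0<s\le1$ and $sp\ge2$. In particular, \eqref{question} holds for all $n\ge3$.
\end{corollary}

The condition $sp\ge2$ is optimal in every dimension (Remark~\ref{rem-sharp}). Some assumption on the target is needed as well.

\begin{theorem}\label{thm-counter}
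Let $\Omega$ be the unit ball of $\mR^3$. There are a closed three-dimensional manifold $\cN$, a constant $C$, and Lipschitz maps $\vp_k:\partial\Omega\to\cN$ such that, for all large $k$, one has $\int_{\partial\Omega}|\nabla\vp_k|^2\le Ck^2$, while every minimizing harmonic map with trace $\vp_k$ has at least $k^3/C$ singular points.
\end{theorem}

\section{Proof of Theorem~\ref{thm-main}}

Our starting point is the idea behind \eqref{degree} in \cite{Ng17}. On a ball of radius $r$ where the map oscillates, one applies a Poincar\'e inequality with exponent $1$ rather than $q$. The resulting lower bound is carried by pairs of points at distance $O(\delta r)$, and Fubini's theorem then produces the exponent $q$ together with the factor $\delta^q$.

This argument counts the balls of $\partial\Omega$ on which $\vp$ oscillates. The new difficulty is that a minimizer, unlike the average extension used for the degree, depends on $\vp$ in a nonlinear and nonlocal way. We therefore compare $u$ with $\vp$ in the scaling of the exponent $1$, and we charge each singularity to oscillations of $\vp$ at comparable or smaller scales (Proposition~\ref{prop-count}). Such a comparison survives the passage to $q>1$.

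\subsection{Oscillation of the boundary data}

Set $m=n-1$, $Q(\xi,r)=\xi+(-r,r)^m$, and
$$
\osc(f,D)=\fint_D\fint_D|f(y)-f(z)|\,dy\,dz .
$$
If $f$ takes its values in $\cN$, then $\fint_D|f-c|\le\osc(f,D)$ for some $c\in\cN$. Also,
\begin{equation}\label{osc-mono}
\osc(f,D)\le(|D'|/|D|)^2\osc(f,D')\quad\text{for }D\subset D'.
\end{equation}
The next lemma is the case $p=1$ of \cite[Theorem 1]{Ng11}. It is stated there for balls, and a bi-Lipschitz change of variables gives it for cubes.

\begin{lemma}\label{lem-poincare}
Let $f$ be a real bounded measurable function on $Q=Q(\xi,r)$. For all $\delta>0$,
$$
\osc(f,Q)\le C(m)\Bigg(r^{1-m}\mathop{\int_Q\int_Q}_{|f(y)-f(z)|>\delta}\frac{\delta}{|y-z|^{m+1}}\,dy\,dz+\delta\Bigg).
$$
\end{lemma}

Fix a cube $Q_0\subset\mR^m$. For a map $f$ defined on $Q_0$, let
$$
E_\eps(f)=\{(\xi,r):\ Q(\xi,r)\subset Q_0,\ \osc(f,Q(\xi,r))>\eps\},
$$
and let $E'_\eps(f)$ be the part of $E_\eps(f)$ where $Q(\xi,6r)\subset Q_0$. The argument of \cite{Ng17} gives the following.

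\begin{lemma}\label{lem-nguyen}
Let $\eps>0$ and $q>1$. There are $C,\delta_0>0$ such that, for all measurable $f:Q_0\to\cN$ and $0<\delta<\delta_0$,
$$
\iint_{E_\eps(f)}\frac{d\xi\,dr}{r^{1+q}}\le C\mathop{\int_{Q_0}\int_{Q_0}}_{|f(y)-f(z)|>\delta}\frac{\delta^q}{|y-z|^{m+q}}\,dy\,dz .
$$
\end{lemma}

\begin{proof}
Let $(\xi,r)\in E_\eps(f)$ and apply Lemma~\ref{lem-poincare} to the components of $f$. The pairs with $|y-z|>\lambda\delta r$ contribute at most $C/\lambda$ to the right-hand side. Hence, for $\lambda$ large and $\delta_0$ small in terms of $\eps$,
$$
r^{m-1}\le C\mathop{\int_{Q(\xi,r)}\int_{Q(\xi,r)}}_{\substack{|f(y)-f(z)|>\delta\\ |y-z|\le\lambda\delta r}}\frac{\delta}{|y-z|^{m+1}}\,dy\,dz .
$$
Multiply by $r^{-m-q}$ and integrate over $E_\eps(f)$. For fixed $y,z,r$, the point $\xi$ lies in a set of measure at most $(2r)^m$. The lemma follows, since $\int_{|y-z|/(\lambda\delta)}^\infty r^{-q}\,dr=C\delta^{q-1}|y-z|^{1-q}$.
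\end{proof}

Let $\pi:\tilde\cN\to\cN$ be the universal Riemannian covering. As $\pi_1(\cN)$ is finite, $\tilde\cN$ is compact, and we embed it isometrically in a Euclidean space. We write $\Pi$ and $\tilde\Pi$ for the nearest point projections onto $\cN$ and $\tilde\cN$. The next lemma is needed only when $\cN$ is not simply connected. It is a relative of the lifting estimate of Mironescu and Van Schaftingen \cite{MVS}, which is also proved by restriction to lines.

\begin{lemma}\label{lem-lift}
Let $\tilde\eps>0$ and $q>1$. There are $\eps,C>0$ such that, for all $\tilde f\in H^{1/2}(Q_0,\tilde\cN)$ and $f=\pi\circ\tilde f$,
$$
\iint_{E'_{\tilde\eps}(\tilde f)}\frac{d\xi\,dr}{r^{1+q}}\le C\iint_{E_\eps(f)}\frac{d\eta\,dt}{t^{1+q}} .
$$
\end{lemma}

\begin{proof}
We claim that, if $\eps$ is small enough,
\begin{equation}\label{lift-local}
\iint_{E_\eps(f)\cap(Q(\xi,2r)\times(0,4r))}\frac{d\eta\,dt}{t^2}\ge\eps\,r^{m-1}\quad\text{for }(\xi,r)\in E'_{\tilde\eps}(\tilde f).
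\end{equation}
The lemma follows on multiplying by $r^{-m-q}$ and integrating as above, now over $r>t/4$.

To prove \eqref{lift-local}, we may take $\xi=0$ and $r=1$. Write $Q=Q(0,1)$. It suffices to show that $\osc(\tilde f,Q)\le C\sqrt\eps$ if the integral in \eqref{lift-local} is less than $\eps$.

Let $f_t(\eta)$ and $\tilde f_t(\eta)$ be the averages of $f$ and $\tilde f$ over $Q(\eta,t)$. Some point of $Q\times(3,4)$ is not in $E_\eps(f)$. By \eqref{osc-mono}, $\int_{2Q}|f-c|\le C\eps$ for some $c\in\cN$, and so $|f_1-c|\le C\eps$ in $Q$. Let $\Gamma$ be the set of Lebesgue points $\eta\in Q$ of $\tilde f$ such that $|f_t(\eta)-c|\le\sqrt\eps$ for all $t\le1$. The maximal theorem gives $|Q\setminus\Gamma|\le C\sqrt\eps$.

Fix a coordinate direction and consider the lines $\ell$ in this direction which meet $Q$. Suppose that $\osc(f,Q(\eta,t))>3^{2m}\eps$ for some $\eta\in\ell\cap Q$ and $t\le1$. By \eqref{osc-mono}, $E_\eps(f)$ contains
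$$
\{(\eta',t'):\ \eta'\in\ell,\ |\eta'-\eta|<t,\ 2t<t'<3t\},
$$
and the integral of $(t')^{-2}$ over this rectangle is $1/3$. Such lines therefore form a set of measure at most $3\eps$. Next, Fubini's theorem gives
$$
\int_0^3\int_{2Q}\osc(\tilde f,Q(\eta,t))^2\,\frac{d\eta\,dt}{t^2}\le C[\tilde f]^2_{H^{1/2}}<\infty .
$$
The corresponding integral over $(\ell\cap2Q)\times(0,3)$ is thus finite for almost every $\ell$. Using the same rectangles, we conclude that all lines outside a set of measure $3\eps$ satisfy
$$
\sup_{\eta\in\ell\cap Q,\ t\le1}\osc(f,Q(\eta,t))\le3^{2m}\eps
\quad\text{and}\quad
\lim_{t\to0}\ \sup_{\eta\in\ell\cap Q}\osc(\tilde f,Q(\eta,t))=0 .
$$

For such a line, $\gamma(\eta,t)=\Pi f_t(\eta)$ is defined and continuous on $(\ell\cap Q)\times(0,1]$. Moreover, $\dist(\tilde f_t,\tilde\cN)$ and $|\pi(\tilde\Pi\tilde f_t)-\gamma(\cdot,t)|$ tend to $0$ uniformly as $t\to0$. Hence $\gamma$ has a continuous lifting $\tilde\gamma$ with $\tilde\gamma(\cdot,t)-\tilde f_t\to0$: for small $t$ take the preimage of $\gamma$ nearest to $\tilde f_t$, and extend by the homotopy lifting property.

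Let $y,z\in\ell\cap\Gamma$. Along the polygonal path $(y,0)\to(y,1)\to(z,1)\to(z,0)$, the map $\gamma$ stays within $C\sqrt\eps$ of $c$. So $\tilde\gamma$ stays in one sheet over this neighborhood of $c$, and $|\tilde f(y)-\tilde f(z)|\le C\sqrt\eps$. Since $\tilde f$ is bounded, the average of $|\tilde f(y)-\tilde f(z)|$ over the pairs of points of $Q$ which differ in one given coordinate is at most $C\sqrt\eps$. Changing the coordinates one at a time, we get $\osc(\tilde f,Q)\le C\sqrt\eps$.
\end{proof}

\subsection{A regularity criterion}\label{sec-reg}

In Sections~\ref{sec-reg} and~\ref{sec-count}, \emph{the target $\cN$ is simply connected}. In order to apply the results to liftings, we replace $\overline\Omega$ by a finite connected covering $M$ of it, with the flat metric. We write $|x-y|$ for the distance in $M$, $B(x,r)$ for its balls, and
$$
d(x)=\dist(x,\partial M),\qquad\Lambda_t=\{t/2<d<3t\},\qquad\chi_t=\min\{1,(d/t-1)_+\}.
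$$
The same notation is used in the half-space $\mR^n_+$, where $B_R^+=B(0,R)\cap\mR^n_+$. A map is \emph{minimizing in} $U$ if it minimizes the energy with respect to changes on compact subsets of $U\cap\{d>0\}$. We call $u\in H^1(M,\cN)$ \emph{admissible} if it is minimizing in every open set which projects injectively to $\overline\Omega$. These sets include all small balls and all balls $B(x,d(x))$. The constants $C$ depend only on $M$ and $\cN$.

We use the following known results.

\begin{enumerate}
\item[(F1)] \emph{Projection} (\cite{HKL}; \cite[Lemma 6.1 and the proof of Theorem 6.2]{HL}). If $f$ is an $H^1$ map with values in the convex hull of $\cN$, there is an $\cN$-valued $H^1$ map $\hat f$ with $\hat f=f$ on $\{f\in\cN\}$ and $\int_{\{f\notin\cN\}}|\nabla\hat f|^2\le C(\cN)\int_{\{f\notin\cN\}}|\nabla f|^2$. This is where simple connectedness is used.

\item[(F2)] \emph{Small energy regularity} \cite{SU1}. If $u$ is minimizing in a Euclidean ball $B(x,r)$ and $e=r^{2-n}\int_{B(x,r)}|\nabla u|^2$ is small enough, then $u$ is smooth and $r^2|\nabla u|^2\le Ce$ in $B(x,r/2)$.

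\item[(F3)] \emph{Compactness} \cite{HL,Lu}. A weak $H^1_{\rm loc}$ limit of maps which are minimizing in an open set of $\mR^n$ is minimizing there.

\item[(F4)] \emph{Constant boundary data} (\cite{SU2}; \cite[Section 5]{HL}). Let $w:\mR^n_+\to\cN$ have constant trace and minimize the energy in each $B_R^+$ among maps with the same trace on $\partial B_R^+$. Then, for $\rho<R$,
$$
R^{2-n}\int_{B_R^+}|\nabla w|^2-\rho^{2-n}\int_{B_\rho^+}|\nabla w|^2\ge\int_{B_R^+\setminus B_\rho^+}|x|^{2-n}|\partial_rw|^2 .
$$
If $w$ is also homogeneous of degree $0$, it is constant.

\item[(F5)] \emph{Interior bound} (Naber and Valtorta \cite[Theorem 1.6]{NV}). If $u$ is minimizing in a Euclidean ball $B(x,2r)$ and $r^{2-n}\int_{B(x,2r)}|\nabla u|^2\le E$, then $\cH^{n-3}(\sing u\cap B(x,r))\le C(n,\cN,E)r^{n-3}$.
\end{enumerate}

The first lemma is the Caccioppoli inequality of \cite{HKL}, together with a variant in which the boundary data are replaced by the values of $u$ on a layer.

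\begin{lemma}\label{lem-cacc}
Let $c\in\cN$. If $u$ is minimizing in $B(y,2\rho)$ and $2\rho<d(y)$, then
\begin{equation}\label{cacc-int}
\int_{B(y,\rho)}|\nabla u|^2\le\frac C{\rho^2}\int_{B(y,2\rho)}|u-c|^2\le C\rho^{n-2}.
\end{equation}
If $y$ is arbitrary, $u$ is minimizing in $B(y,3\rho)$, and $0<t\le\rho$, then
\begin{equation}\label{cacc-layer}
\int_{B(y,\rho)}\big|\nabla\big(\chi_t(u-c)\big)\big|^2\le\frac C{\rho^2}\int_{B(y,2\rho)}|u-c|^2+\frac C{t^2}\int_{B(y,3\rho)\cap\Lambda_t}|u-c|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set
$$
e(\rho')=\int_{B(y,\rho')\cap\{d>2t\}}|\nabla u|^2,\qquad
T=\int_{B(y,2\rho)\cap\{t<d<2t\}}\big(|\nabla u|^2+t^{-2}|u-c|^2\big).
$$
For $\rho\le\rho_1<\rho_2<2\rho$, let $\zeta$ be a cut-off function between $B(y,\rho_1)$ and $B(y,\rho_2)$. The map $f=u-\zeta\chi_t(u-c)$ equals $c$ in $B(y,\rho_1)\cap\{d>2t\}$ and equals $u$ outside $B(y,\rho_2)\cap\{d>t\}$. Comparing $u$ with the map $\hat f$ of (F1), we find
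$$
e(\rho_1)\le C\big(e(\rho_2)-e(\rho_1)\big)+\frac{C}{(\rho_2-\rho_1)^2}\int_{B(y,2\rho)}|u-c|^2+CT .
$$
Add $Ce(\rho_1)$ to both sides and iterate \cite[Chapter V, Lemma 3.1]{Gi}. This gives
$$
e(\rho)\le C\rho^{-2}\int_{B(y,2\rho)}|u-c|^2+CT .
$$
If $2\rho<d(y)$, then $T=0$ for small $t$, and \eqref{cacc-int} follows. In general, we apply \eqref{cacc-int} on balls of radius $t/4$ centered in the domain of integration of $T$, and get $T\le Ct^{-2}\int_{B(y,3\rho)\cap\Lambda_t}|u-c|^2$. The left-hand side of \eqref{cacc-layer} is at most $e(\rho)+2T$.
\end{proof}

The next lemma is a form of the uniform boundary regularity of \cite{AL,MMS}. We include a proof because our maps are assumed to be minimizing only in the interior.

\begin{lemma}\label{lem-half}
For every $\tau>0$ there is $R\ge6$ with the following property. If $w\in H^1(B_R^+,\cN)$ is minimizing in $B_R^+$ and has constant trace $c$ on $\{x_n=0\}$, then $\int_{B_6^+}|w-c|^2<\tau$.
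\end{lemma}

\begin{proof}
For such a map, the last term of \eqref{cacc-layer} with $y=0$ tends to $0$ with $t$, by the Poincar\'e inequality on vertical segments. Hence
\begin{equation}\label{cacc-half}
\int_{B_\rho^+}|\nabla w|^2\le\frac C{\rho^2}\int_{B_{2\rho}^+}|w-c|^2\le C\rho^{n-2}\quad\text{for }3\rho\le R.
\end{equation}
If the lemma fails, \eqref{cacc-half} and (F3) yield a map $w$ which is minimizing in $\mR^n_+$, has constant trace $c$, satisfies \eqref{cacc-half} for all $\rho$, and is not constant.

Such a map satisfies the assumptions of (F4). Indeed, let $w'$ be a competitor with the same trace, equal to $w$ outside some $B_\rho^+$. The map $f=w+\chi_t(w'-w)$ lies in $\cN$ outside $B_\rho^+\cap\{t<d<2t\}$. Its energy on this set tends to $0$ with $t$, by the same Poincar\'e inequality. It remains to compare $w$ with $\hat f$ and let $t\to0$.

By (F4) and \eqref{cacc-half}, $\int_{\mR^n_+}|x|^{2-n}|\partial_rw|^2<\infty$. So, along a sequence $R_i\to\infty$, the maps $w(R_i\,\cdot)$ converge weakly in $H^1$ and strongly in $L^2$, on bounded sets, to a map which is homogeneous of degree $0$. This limit is minimizing and has trace $c$. By the previous paragraph and (F4), it equals $c$. Now \eqref{cacc-half} gives $R_i^{2-n}\int_{B_{R_i}^+}|\nabla w|^2\to0$, and the monotonicity in (F4) shows that $w$ is constant. This is a contradiction.
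\end{proof}

In the following criterion, it is essential that $A$ may be large and that $K_0$ does not depend on it.

\begin{lemma}\label{lem-criterion}
For every $\sigma>0$ there is $K_0$ such that, for every $A>0$, there is $\theta_0>0$ with the following property. Let $u$ be admissible, $0<r,\theta<\theta_0$, $2r\le d(x)<4r$, and $c\in\cN$. If
$$
\int_{B(x,K_0r)\cap\Lambda_{\theta r}}|u-c|^2\le A\theta^2r^n,
$$
then $u$ is smooth and $|u-c|\le\sigma/2$ in $B(x,r/4)$.
\end{lemma}

\begin{proof}
By \eqref{cacc-int} and (F2), there is $\tau>0$ such that the conclusion holds whenever $\int_{B(x,r)}|u-c|^2<\tau r^n$. Take $R$ from Lemma~\ref{lem-half} and set $K_0=6R+4$.

Suppose that, for some $A$, there are counterexamples $u_i,x_i,c_i$ with $r_i,\theta_i\to0$. Place the origin at the boundary point nearest to $x_i$, rotate, and dilate by $1/r_i$. The domains converge locally to $\mR^n_+$, and $x_i$ lies on the vertical axis at a height between $2$ and $4$. We may assume that $c_i\to c$.

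Extend $\chi_{\theta_i}(u_i-c_i)$ by zero outside the domain. By \eqref{cacc-layer} with $y=0$ and $\rho=2R$, these maps are bounded in $H^1$ of the Euclidean ball of radius $R$. A subsequence converges weakly in $H^1$ and strongly in $L^2$. The limit vanishes in the lower half-ball; write it as $w-c$ in $B_R^+$. On each compact subset of $B_R^+$ we have $\chi_{\theta_i}=1$ for large $i$. Thus $w\in H^1(B_R^+,\cN)$ has trace $c$ on $\{x_n=0\}$ and is minimizing by (F3). Lemma~\ref{lem-half} gives $\int_{B(x_i,1)}|u_i-c_i|^2<\tau$ for large $i$, a contradiction.
\end{proof}

\subsection{Counting the bad balls}\label{sec-count}

Let $G$ and $P$ be the Dirichlet Green function and the Poisson kernel of $M$. We use the same letters for the associated integral operators. We have the classical bounds (see, e.g., \cite{GW})
\begin{equation}\label{kernels}
G(y,z)\le C\min\Big\{\frac1{|y-z|^{n-2}},\frac{d(y)d(z)}{|y-z|^n}\Big\},\qquad P(y,\xi)\le\frac{Cd(y)}{|y-\xi|^n}.
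\end{equation}
Since $|\{d<t\}\cap B(z,\rho)|\le Ct\rho^{n-1}$, they imply
\begin{equation}\label{kernels-layer}
\int_{\Lambda_t}G(y,z)\,dy\le Ct\min\{t,d(z)\},\qquad\int_{\Lambda_t}P(y,\xi)\,dy\le Ct .
\end{equation}

Let $u$ be admissible with trace $\vp$, and let $h=P\vp$ be the harmonic extension of $\vp$. The next lemma says that the nonlinearity matters only where $u$ is far from $h$. Testing the equation with the Green function goes back to \cite{HW}; related estimates are used in \cite{DK} to construct harmonic maps with small BMO data.

\begin{lemma}\label{lem-potential}
There is $\sigma=\sigma(\cN)>0$ such that, for all $c\in\cN$,
\begin{equation}\label{potential}
|u-c|\le C\,P(|\vp-c|)+CV\quad\text{a.e.},\qquad\text{where }V=G\big(1_{\{|u-h|>\sigma\}}|\nabla u|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Set $v=u-h\in H_0^1\cap L^\infty$ and $S=G(|\nabla u|^2)\in L^1$. The Euler--Lagrange equation gives
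$$
\int_M\nabla v\cdot\nabla\psi=\int_MF\cdot\psi\quad\text{for }\psi\in H^1_0\cap L^\infty,\qquad|F|\le C_0|\nabla u|^2,
$$
with $C_0=C_0(\cN)$. Hence $v=GF$ and $|v|\le C_0S$. Taking $\psi=v\,Gg$ with $0\le g\in C_c^\infty$, we get
$$
\int_M|\nabla v|^2\,Gg+\frac12\int_M|v|^2g=\int_M(F\cdot v)\,Gg .
$$
Therefore $G(|\nabla v|^2)\le C_0G(|v||\nabla u|^2)\le C_0\sigma S+CV$. The function $P(|\vp-c|^2)-|h-c|^2$ is nonnegative and its Laplacian is $-2|\nabla h|^2$, so $2G(|\nabla h|^2)\le P(|\vp-c|^2)$. It follows that
$$
S\le P(|\vp-c|^2)+2C_0\sigma S+CV .
$$
Choose $\sigma=1/(4C_0)$ and absorb the middle term. Since $\vp$ is bounded and $|u-c|\le P(|\vp-c|)+C_0S$, we obtain \eqref{potential}.
\end{proof}

Fix this $\sigma$. For $k\in\mZ$, let $r_k=2^{-k}$ and let $X_k$ be a maximal $r_k/4$-separated subset of $\{2r_k\le d<4r_k\}$. This layer is covered by the balls $W_x=B(x,r_k/4)$, $x\in X_k$. Call $x$ \emph{bad} if $W_x$ contains a singular point of $u$ or a point where $|u-h|>\sigma$. Given $K\ge4$ and $\theta>0$, set $D_x=\partial M\cap B(x,2Kr_k)$ for $x\in X_k$, and
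$$
a_k=r_k^{n-2}\,\#\{x\in X_k:\ x\text{ is bad}\},\qquad
b_k=r_k^{n-2}\,\#\{x\in X_k:\ \osc(\vp,D_x)>\theta\}.
$$

\begin{proposition}\label{prop-count}
There are $K$, $\theta$, and $k_0$, depending only on $M$ and $\cN$, such that every admissible map satisfies
\begin{equation}\label{count}
\sum_{k\ge l}a_k\le2\sum_{k\ge l}b_k\quad\text{for all }l\ge k_0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the sum $\sum_ka_k$ is finite.} By (F2) and the gradient estimate for harmonic functions, each bad $x\in X_k$ satisfies
$$
r_k^{n-2}\le C\int_{B(x,r_k)}\big(|\nabla u|^2+|\nabla h|^2+d^{-2}|u-h|^2\big).
$$
These balls have bounded overlap, and the integrand is in $L^1(M)$ by Hardy's inequality.

\medskip
\emph{Step 2: estimates for $V$.} Let $Z_j$ be the union of the balls $W_x$ with $x\in X_j$ bad, and let $V_j=G(1_{Z_j}|\nabla u|^2)$. Then $V\le\sum_jV_j$. By \eqref{cacc-int}, each of these balls carries energy at most $Cr_j^{n-2}$. So \eqref{kernels-layer} gives
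\begin{equation}\label{V-L1}
\int_{\Lambda_t}V_j\le Ct\min\{t,r_j\}\,a_j .
\end{equation}
If $r_j\ge4t$ and $y\in\Lambda_t$, then $|y-x|\ge r_j$ for $x\in X_j$. A ball of radius $\rho\ge r_j$ contains at most $C(\rho/r_j)^{n-1}$ points of $X_j$. Hence, by \eqref{kernels},
\begin{equation}\label{V-Linf}
V_j(y)\le C\sum_{x\in X_j}\frac{t\,r_j^{n-1}}{|y-x|^n}\le\frac{Ct}{r_j}\quad\text{for }y\in\Lambda_t,\ r_j\ge4t .
\end{equation}

Now let $\theta=2^{-J}$ with $J\ge2$, let $t=\theta r_k$, and set $Y_k=\min\{1,\sum_{j\ge k}V_j\}$. By \eqref{V-Linf}, $\sum_{j<k}V_j\le C\theta$ on $\Lambda_t$. As $u$ and $\vp$ are bounded, \eqref{potential} yields
\begin{equation}\label{layer-pointwise}
|u-c|^2\le C\big(P(|\vp-c|)+\theta^2+Y_k^2\big)\quad\text{a.e.\ on }\Lambda_t .
\end{equation}
By the Cauchy--Schwarz inequality,
$$
Y_k^2\le2\sum_{j\ge k,\ r_j<4t}V_j+C\sum_{j\ge k,\ r_j\ge4t}(r_j/t)^{1/2}V_j^2 .
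$$
We use \eqref{V-L1} in the first sum, and both \eqref{V-L1} and \eqref{V-Linf} in the second. Since $r_j/t=2^{k+J-j}$, we obtain
\begin{equation}\label{Y}
\int_{\Lambda_t}Y_k^2\le Ct^2\sum_{j\ge k}2^{-|j-k-J|/2}a_j ,
\end{equation}
with $C$ independent of $J$.

\medskip
\emph{Step 3: absorption.} We choose $K$, $A$, $\theta$, $k_0$ in this order. The constants $C_K$ may depend on $K$, but not on $A$ or $\theta$. Let $k\ge k_0$, $r=r_k$, and $t=\theta r$. Let $x\in X_k$ be a bad point with $\osc(\vp,D_x)\le\theta$, and pick $c\in\cN$ with $\fint_{D_x}|\vp-c|\le\theta$. By \eqref{kernels},
\begin{equation}\label{P-split}
P(|\vp-c|)\le P(1_{D_x}|\vp-c|)+\frac{Cd}{Kr}\quad\text{in }B(x,Kr).
\end{equation}
In particular, $|h-c|\le C_K\theta+C/K\le\sigma/2$ in $W_x$, if $K\ge K_0$ is fixed large enough and $\theta$ is small. Since $x$ is bad, the conclusion of Lemma~\ref{lem-criterion} fails. Provided that $\theta$ and $r_{k_0}$ are less than $\theta_0$, we thus have
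$$
A\theta^2r^n<\int_{B(x,Kr)\cap\Lambda_t}|u-c|^2\le C_K\theta^2r^n+C\int_{B(x,Kr)\cap\Lambda_t}Y_k^2 .
$$
The second inequality follows from \eqref{layer-pointwise}, \eqref{P-split}, and \eqref{kernels-layer}. If $A\ge2C_K$, this gives
$$
r^{n-2}\le\frac{C}{At^2}\int_{B(x,Kr)\cap\Lambda_t}Y_k^2 .
$$
Sum over all such $x$. The balls $B(x,Kr)$ overlap at most $C_K$ times, so \eqref{Y} implies
$$
a_k\le b_k+\frac{C_K}A\sum_{j\ge k}2^{-|j-k-J|/2}a_j .
$$
Summing over $k\ge l$, we find $\sum_{k\ge l}a_k\le\sum_{k\ge l}b_k+(C_K/A)\sum_{j\ge l}a_j$. We fix $A$ so large that also this last factor is at most $1/2$. By Step 1, the last sum is finite and can be absorbed.
\end{proof}

\subsection{Conclusion}

We return to a target $\cN$ with finite fundamental group.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm-main}.}
On each simply connected Lipschitz subdomain of $\Omega$, the map $u$ has an $H^1$ lifting to $\tilde\cN$, unique up to deck transformations \cite{BC}. By gluing these local liftings, we obtain a connected covering $M$ of $\overline\Omega$ with at most $\#\pi_1(\cN)$ sheets, and a map $\tilde u\in H^1(M,\tilde\cN)$ which lifts $u$. Since $\pi$ is a local isometry, $\tilde u$ is admissible and $\sing\tilde u$ is the preimage of $\sing u$. As $\pi_1(\overline\Omega)$ is finitely generated, there are only finitely many possible $M$, so we may regard $M$ as fixed. Let $\tilde\vp\in H^{1/2}(\partial M,\tilde\cN)$ be the trace of $\tilde u$. We apply Section~\ref{sec-count} to $\tilde u$ and $\tilde\vp$.

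\medskip
\emph{Step 1: near the boundary.} Cover $\partial M$ by finitely many coordinate cubes $Q_0$ whose closures project injectively to $\partial\Omega$, in such a way that the concentric cubes of half the size still cover $\partial M$. Increase $k_0$ if necessary. Let $k\ge k_0$ and let $x\in X_k$ satisfy $\osc(\tilde\vp,D_x)>\theta$. In one of the charts, the pairs $(\xi,r)$ with
$$
D_x\subset Q(\xi,r),\qquad r_k\le r\le Cr_k,\qquad Q(\xi,6r)\subset Q_0
$$
form a set of measure at least $r_k^n/C$. By \eqref{osc-mono}, this set lies in $E'_{\tilde\eps}(\tilde\vp)$ for a fixed $\tilde\eps>0$. These sets have bounded overlap as $x$ and $k$ vary. Lemmas~\ref{lem-lift} and~\ref{lem-nguyen} therefore give
$$
\sum_{k\ge k_0}r_k^{1-q}b_k\le CI_{\delta,q}(\vp)\quad\text{for }0<\delta<\delta_0 .
$$
The sequence $(r_k^{1-q})_{k\ge k_0}$ is increasing, so it is a positive combination of the indicator functions of the sets $\{k\ge l\}$, $l\ge k_0$. Hence \eqref{count} implies
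\begin{equation}\label{weighted}
\sum_{k\ge k_0}r_k^{1-q}a_k\le2\sum_{k\ge k_0}r_k^{1-q}b_k\le CI_{\delta,q}(\vp).
\end{equation}
By \eqref{cacc-int} and (F5), $\cH^{n-3}(\sing\tilde u\cap W_x)\le Cr_k^{n-3}$ for $x\in X_k$. This set is empty unless $x$ is bad. Writing $d$ also for the distance to $\partial\Omega$, we deduce from \eqref{weighted} that
\begin{equation}\label{near}
\int_{\sing u\cap\{d<4r_{k_0}\}}d^{\,2-q}\,d\cH^{n-3}\le CI_{\delta,q}(\vp).
\end{equation}

\medskip
\emph{Step 2: away from the boundary.} By \eqref{cacc-int} and (F5) again, the integral of $d^{\,2-q}$ over $\sing u\cap\{d\ge4r_{k_0}\}$ is at most a constant. In view of \eqref{near}, it suffices to show that this set is empty when $\delta$ and $I_{\delta,q}(\vp)$ are small enough.

Suppose that this fails for minimizers $u_i$ with traces $\vp_i$, where $\delta_i\to0$ and $I_{\delta_i,q}(\vp_i)\to0$. Lemmas~\ref{lem-lift} and~\ref{lem-nguyen} show that, for each $\tilde\eps>0$, the measure of $E'_{\tilde\eps}(\tilde\vp_i)$ tends to $0$ in each chart. By \eqref{osc-mono}, $\osc(\tilde\vp_i,D)\to0$ for every small ball $D$ of $\partial M$. Along a subsequence, $\tilde\vp_i$ thus converges in $L^1(\partial M)$ to a locally constant map $\tilde\vp_\infty$. Since $\partial\Omega$ is connected, $\pi\circ\tilde\vp_\infty$ is a constant $c$. Moreover, by \eqref{weighted}, the sums $\sum_{j\ge k_0}a_j$ associated with $\tilde u_i$ tend to $0$.

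Fix a small $t>0$ and let $i$ be large in terms of $t$. The constants below do not depend on $t$ or $i$. There are no bad points in $X_j$ when $j\ge k_0$ and $r_j\ge t/20$. When $r_j<t/20$, the set $Z_j$ is at distance at least $t/4$ from $\Lambda_t$. Using \eqref{V-Linf} for $j<k_0$, we get
$$
V\le Ct+Ct^{2-n}\sum_{j\ge k_0}a_j\le Ct\quad\text{on }\Lambda_t .
$$
Let $\tilde c$ be the value of $\tilde\vp_\infty$ on a component of $\partial M$. On the part of $\Lambda_t$ next to this component, \eqref{kernels} gives
$$
P(|\tilde\vp_i-\tilde c|)\le Ct+Ct^{1-n}\|\tilde\vp_i-\tilde\vp_\infty\|_{L^1}\le Ct ,
$$
and so $|\tilde u_i-\tilde c|\le Ct$ there, by \eqref{potential}. We apply \eqref{cacc-int} on balls of radius $t/4$ and project to $\Omega$. This yields
$$
|u_i-c|\le Ct\ \text{ in }\{t<d<2t\},\qquad\int_{\{t<d<2t\}}|\nabla u_i|^2\le Ct .
$$
The map $\Pi\big(u_i-\chi_t(u_i-c)\big)$ is well defined. It equals $u_i$ in $\{d<t\}$ and $c$ in $\{d>2t\}$. By the minimality of $u_i$ in $\Omega$, we get $\int_{\{d>t\}}|\nabla u_i|^2\le Ct$. If $t$ is small enough, (F2) shows that $u_i$ has no singular point in $\{d\ge4r_{k_0}\}$. This contradiction completes the proof. \qed

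\begin{remark}
The connectedness of $\partial\Omega$ was used only to show that $\pi\circ\tilde\vp_\infty$ is constant. Without it, the same proof gives \eqref{main} with $\int_{\partial\Omega}\int_{\partial\Omega}|\vp(x)-\vp(y)|^p\,dx\,dy$ added to $I_{\delta,q}(\vp)$, for any fixed $p\ge1$. For $s<1$, Corollary~\ref{cor} therefore holds in every bounded smooth domain.
\end{remark}

\begin{remark}
If $\vp$ is continuous, or merely in VMO, then \eqref{lift-local} shows that $b_k=0$ for large $k$. By \eqref{count}, $u$ has no singular point in a neighborhood of $\partial\Omega$. The width of this neighborhood depends only on $\Omega$, $\cN$, and the VMO modulus of $\vp$, and not on the energy of $u$.
\end{remark}

\begin{remark}\label{rem-sharp}
Estimate \eqref{law} fails for $sp<2$; for $n=3$ this is in \cite{MMS}. Let $\Omega$ be the unit ball and write $x=(z,y,x_n)\in\mR^2\times\mR^{n-3}\times\mR$. Let $\omega:\mR^2\to\mS^2$ be smooth, of degree one, and equal to $c$ outside the unit disc. For small $\rho$, set $\vp=\omega(z/(\rho-|y|))$ where $|y|<\rho$ and $x_n<0$, and $\vp=c$ elsewhere on $\partial\Omega$. This map is bounded and in $H^1$, hence in $W^{s,p}$, and $[\vp]^p_{W^{s,p}}\le C\rho^{n-1-sp}$ by scaling. Consider a three-dimensional slice $\{y=y_0\}$ with $|y_0|<\rho$. Near its boundary, $\vp$ is Lipschitz, so a minimizer $u$ is continuous there \cite{HL}. As $\vp$ has degree $\pm1$ on this boundary, the slice meets $\sing u$. Thus $\cH^{n-3}(\sing u)\ge\rho^{n-3}/C$, which contradicts \eqref{law} as $\rho\to0$.
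\end{remark}

\section{Proof of Theorem~\ref{thm-counter}}

The boundary data will wind $k$ times around a three-dimensional torus with a hole, so that they enclose about $k^3$ copies of the hole. Periodic maps of this kind were used by Detaille and Van Schaftingen \cite{DVS} in the weak approximation problem. Here we must also prevent the singularities from merging. We do so by taking the hole small, which forces every minimizer to be almost affine.

Let $\mT=\mR^3/\mZ^3$ and let $\alpha>0$ be small. The constants $C$ do not depend on $\alpha$ or $k$. Choose $\psi\in C^\infty(\mT)$, with $0$ as a regular value, such that $\{\psi<0\}$ is a ball containing $B(0,\alpha)$ and $\psi=1$ outside $B(0,2\alpha)$. Set
$$
\cN=\{(y,z)\in\mT\times\mR:\ z^2=\psi(y)\},
$$
with the induced metric. This is a connected sum of two tori. The projection $F(y,z)=y$ does not increase lengths, and its image omits $B(0,\alpha)$.

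Define $\Phi(y)=2\alpha y/|y|$ in $B(0,2\alpha)$ and $\Phi(y)=y$ elsewhere on $\mT$. For $b\in[0,1]^3$, let $w_b(x)=(\Phi(kx+b),1)\in\cN$. We have $\int_{B(0,2\alpha)}|\nabla\Phi|^2\le C\alpha^3$, and $|\nabla\Phi|^2=3$ outside this ball. By averaging, we find $b$ such that $kx+b\notin\mZ^3$ on $\partial\Omega$ and
$$
\int_\Omega|\nabla w_b|^2\le3k^2|\Omega|+C\alpha^3k^2,\qquad\int_{\partial\Omega}|\nabla w_b|^2\le Ck^2 .
$$
Let $\vp_k$ be the restriction of $w_b$ to $\partial\Omega$, and let $u$ be any minimizer with this trace.

The map $F\circ u$ has a lifting $U\in H^1(\Omega,\mR^3)$ \cite{BC}. Since an integer-valued $H^{1/2}$ function on $\partial\Omega$ is constant, we can choose $U$ with $|U-kx-b|\le2\alpha$ on $\partial\Omega$. By minimality and the divergence theorem, for $k\ge\alpha^{-2}$,
\begin{equation}\label{affine}
\int_\Omega|\nabla U-k\,\mathrm{Id}|^2=\int_\Omega|\nabla U|^2-3k^2|\Omega|-2k\int_\Omega\operatorname{div}(U-kx-b)\le C\alpha^3k^2 .
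\end{equation}

Let $L\ge1$ and let $k$ be large. The ball $\Omega$ contains at least $(k/L)^3/C$ disjoint balls $B(x_0,2L/k)$. By \eqref{affine}, on at least half of them the average of $|\nabla U-k\,\mathrm{Id}|^2$ is at most $C\alpha^3k^2$, with $C$ independent of $L$. We claim that, for suitable $\alpha$ and $L$, each of these balls contains a singular point. This will prove the theorem.

Suppose that $u$ is smooth in such a ball. There is $\rho\in(L/k,2L/k)$ such that the map $f(\xi)=U(x_0+\rho\xi)/(k\rho)$ satisfies
$$
\int_{\mS^2}|\nabla f-\mathrm{Id}|^2\le C\alpha^3 .
$$
The volume $\int_{B(0,1)}\det\nabla f$ depends only on the restriction of $f$ to $\mS^2$. By Wente's inequality \cite{We}, it is a cubic form which is continuous for the Dirichlet seminorm on $\mS^2$. So we can fix $\alpha$, independently of $L$ and $k$, such that this volume is at least $|B(0,1)|/2>1$.

On the other hand, the volume form of $\mT$ is exact on $\mT\setminus\{0\}$. It has a primitive $\beta$ which is bounded outside $B(0,\alpha)$. By Stokes' theorem,
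$$
(k\rho)^3\le\int_{B(x_0,\rho)}\det\nabla U=\int_{\partial B(x_0,\rho)}(F\circ u)^*\beta\le C_\alpha\int_{\partial B(x_0,\rho)}|\nabla U|^2\le C_\alpha'(k\rho)^2 .
$$
Since $k\rho>L$, this is impossible once $L>C'_\alpha$. \qed

\end{document}
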